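\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\def\BC{\mathbb C}\def\BZ{\mathbb Z}\def\BQ{\mathbb Q}
\def\CA{\mathcal A}\def\CC{\mathcal C}\def\CF{\mathcal F}\def\CH{\mathcal H}
\def\CN{\mathcal N}\def\CS{\mathcal S}\def\CZ{\mathcal Z}
\def\bS{\mathbf S}\def\bT{\mathbf T}\def\bH{\mathbf H}\def\bc{\mathbf c}
\def\e{\varepsilon}\def\z{\zeta}\def\th{\theta}\def\ga{\gamma}\def\P{\Phi}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Deg}{Deg}
\DeclareMathOperator{\Feg}{Feg}\DeclareMathOperator{\Uch}{Uch}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\cl}{cl}\DeclareMathOperator{\Top}{top}
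\def\spe{{\mathrm{sp}}}

\title{Spetses for finite Coxeter groups, from Soergel bimodules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $W$ be a finite Coxeter group. Soergel bimodules attach a multifusion
category to each two-sided cell of $W$. We take the simple objects of the
Drinfeld centres of these categories as the unipotent characters of $W$, and
prove for them a Lefschetz formula which replaces the count of points on
Deligne--Lusztig varieties.

We deduce that in types $H_3$ and $H_4$ these objects are the unipotent
characters of the spets, with the predicted degrees, Frobenius eigenvalues and
Fourier matrices. In particular the centre attached to the large cell of $H_4$
has $74$ simple objects, and its $S$-matrix is Malle's exotic Fourier
transform. This completes the proof of a conjecture of Lusztig.
\end{abstract}
\maketitle
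\tableofcontents

\section{From Weyl groups to finite Coxeter groups}

Let $G$ be a split reductive group over $\mathbb F_q$, with Weyl group $W$. Its
unipotent characters are distributed in families, one for each two-sided cell
of $W$. A unipotent character has a degree, which is a polynomial in $q$, and a
Frobenius eigenvalue. A family has a Fourier matrix, which carries fake degrees
to degrees. All these data depend only on $W$.

Data of the same kind exist when there is no group. Lusztig found the degrees
and eigenvalues for the non-crystallographic Coxeter groups \cite{Lu2}, and the
Fourier matrices for the dihedral groups \cite{Lu3}. Malle \cite{Ma} found the
Fourier matrix of the family of $74$ characters of $H_4$. Brou\'e, Malle and
Michel \cite{BMM} showed that, for every primitive spetsial reflection group,
the degrees and eigenvalues are forced by a list of axioms. They left open the
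problem of a general construction, and of the object which the data describe.

For a Weyl group there is a description which does not mention $G$. Truncated
convolution attaches a multifusion category $\CC_\bc$ to each cell $\bc$, and
Lusztig \cite{Lu5} identified the simple objects of its Drinfeld centre with the
unipotent characters in the family. The category $\CC_\bc$ is defined for every
finite Coxeter group, and he conjectured that its centre gives the data of
\cite{Lu2,Lu3,Ma}; see \cite[7.2]{Lu5} and \cite{RT}. Rogel and Thiel
\cite{RT} confirmed this for dihedral groups and for some cells of $H_3$ and
$H_4$; see also \cite{ERT}. The large cell of $H_4$ remained open. The recent
work of Reeves \cite{Re} and Eteve \cite{Et} on categorical traces concerns
Weyl groups, and \cite{Re} raises the conjecture again.

We prove the conjecture. The main tool holds for every finite Coxeter group,
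with a case-free proof. It is a formula (Theorem~\ref{lef}) for the trace of
the rotation on $\Hom(R,X^{\otimes m})$, where $X$ is a Soergel bimodule, in
terms of the degrees and twists of central objects. For $m=1$ it shows that the
generic degrees are the Fourier transforms of the fake degrees. Applied to
Rouquier complexes, it gives the $\z$-series of the regular elements which
generate their centralisers. With the Ennola transform and Galois conjugation,
this produces $72$ objects for the large cell of $H_4$, and a counting argument
shows that exactly two remain. We never compute the category $\CC_\bc$ itself.

Several ideas are borrowed. Twisting a categorical trace by the grading comes
from \cite{BPW} and from traces of Frobenius. The Vandermonde argument of
\S\ref{cyc} is Lusztig's argument for Coxeter varieties \cite{Lu1}, and the
order of the steps in \S\ref{h4} follows the algorithm of \cite{BMM}. The action
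of the half twist on cells was studied in \cite{BFO} and \cite{EH}. We construct
nothing for non-real reflection groups.

\medskip\noindent\textsc{A particular case.}
Let $W=\{1,s\}$. Both cell categories are trivial, and the two degrees are $1$
and $q$. For $X=B_s$ we have $\Hom(R,X\otimes X)=\BC[x,y]/(x^2-y^2)$, and the
rotation exchanges $x$ and $y$. Its graded trace is
$$
\frac{1+q^2}{1-q^2}=\frac1{1-q^2}\cdot(q+q^{-1})\cdot q .
$$
Here $q$ is the Steinberg degree, and $q+q^{-1}$ is the value of the Steinberg
character on the class of $X$, with the variable $v=q^{1/2}$ replaced by $v^2$.

\section{Cells, Soergel bimodules, centres}

\subsection{The Hecke algebra}
Let $W$ be a finite Coxeter group of rank $r$, with $N$ reflections and degrees
$d_1,\dots,d_r$. Put $q=v^2$, $\z_n=e^{2\pi i/n}$ and $P=\prod(1-q^{d_i})$. Let
$R$ be the ring of polynomial functions on the complexified reflection
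representation, with linear forms in degree $2$. The graded multiplicity in $R$
of an irreducible character $\chi$ is $\Feg_\chi(q)/P$, where $\Feg_\chi$ is
the fake degree.

Let $\CH$ be the Hecke algebra over $\BZ[v^{\pm1}]$, with
$(T_s-v)(T_s+v^{-1})=0$. We normalise its Kazhdan--Lusztig basis $(b_w)$ by
$b_s=v-T_s$. The specialisation $v\mapsto1$, $T_w\mapsto w$ identifies the
irreducible characters of $\CH$ and of $W$. The form $\tau(T_w)=\delta_{w,1}$
defines the generic degrees $D_\chi$ by $\tau/(1-q)^r=\sum_\chi\chi\,D_\chi/P$.

Let $\bc$ be a two-sided cell, $\CF_\bc$ its family of characters and $a$ its
$a$-invariant. We use the following facts \cite{Lu4,GP,Ge}.
\begin{itemize}
\item For $\chi\in\CF_\bc$, the lowest term of $D_\chi$ is $q^a/f_\chi$. The sum
$\delta$ of the valuation and the degree of $D_\chi$ depends only on $\bc$, and
$T_{w_0}^2$ acts on $\chi$ by $q^{N-\delta}$.
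\item The asymptotic ring $J_\bc$ has a basis $(t_x)_{x\in\bc}$. Its unit is
$\sum t_\iota$, where $\iota$ runs over the distinguished involutions in $\bc$.
Its irreducible characters are given by
$\chi(t_x)=\lim_{v\to\infty}v^{-a}\chi(b_x)$, for $\chi\in\CF_\bc$.
\item The family contains a special character $\spe$, whose fake degree has
lowest term $q^a$. The other fake degrees are divisible by $q^{a+1}$. On each
$t_\iota J_\bc t_\iota$, $\spe$ is the Perron--Frobenius character.
\end{itemize}

\subsection{The cell categories}
Let $\CS$ be the category of Soergel bimodules over $R$. We write the tensor
product by juxtaposition and put $\Hom^\bullet=\bigoplus_k\Hom^k$. The shift
$vB$ is defined by $\Hom^k(A,vB)=\Hom^{k-1}(A,B)$. By \cite{So,EW1,EW2}, $\CS$
is pivotal, its Grothendieck ring is $\CH$, and the indecomposable object $B_w$
has class $b_w$. Moreover $\Hom^\bullet(R,B)$ is a free $R$-module of graded
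rank $\tau([B])$, and $\Hom^k(B_x,B_y)$ vanishes for $k<0$ and is
$\delta_{xy}\BC$ for $k=0$.

Call a morphism $B_u\to Y$ \emph{radical} if it is a sum of composites
$f\circ g$, where $g$ is a morphism of positive degree between indecomposable
objects. The quotient $V(u,Y)$ of $\Hom^\bullet(B_u,Y)$ by the radical
morphisms is the graded multiplicity space of $B_u$ in $Y$.

Number the cells so that, for each $i$, the first $i$ of them span an ideal of
$\CH$. Let $\CS_i\subset\CS$ be the corresponding subcategory, and put
$\CS_\bc=\CS_i/\CS_{i-1}$ if $\bc$ is the $i$-th cell. Let $\CC=\CC_\bc$ be the
category of direct sums of the $B_x$ for $x\in\bc$, with morphisms of degree
$0$. For $Y,Z\in\CC$, the object $YZ$ of $\CS_\bc$ is a sum of objects $v^kB_u$
with $k\le a$. The terms with $k=a$ define $Y\odot Z\in\CC$. The projection
$\pi:YZ\to Y\odot Z$ is universal among morphisms of degree $-a$ to objects of
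$\CC$.

By \cite[18.15--18.20]{Lu4} and \cite[\S5]{EW3}, up to duality, $(\CC,\odot)$
is an indecomposable pivotal multifusion category with Grothendieck ring
$J_\bc$. Its unit is $\mathbf1=\bigoplus B_\iota$, and the unit constraint is
induced by a morphism $R\to\mathbf1$ of degree $a$.

\subsection{The centres}
Each $\CC_\iota=B_\iota\odot\CC\odot B_\iota$ is a fusion category with the
same Drinfeld centre $\CZ$ as $\CC$. It is defined over $\mathbb R$, so its
dimensions are real and it is spherical. Thus $\CZ$ is modular. Let $\bS$ be its
unitary $S$-matrix and $\bT$ the diagonal matrix of its twists $\th_\rho$. Then
\begin{equation}\label{sts}
\bS\bT\bS=\bT^{-1}\bS\bT^{-1}.
\end{equation}
For $\rho\in\CZ$ and $x\in\CC$ put $[\rho:x]=\dim\Hom_\CC(\rho,x)$. For $m\ge1$
put
$$
\Theta_m(x)=\bigoplus_{y_1,\dots,y_m\in\bc}\ \bigotimes_{j=1}^m
\Hom_\CC(B_{y_{j-1}},x\odot B_{y_j}),\qquad y_0=y_m .
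$$
The cyclic permutation $\rot$ of the factors acts on this space. It commutes
with the action of $J_\bc$ induced by the functors $-\odot B_z$.

Let $I:\CC\to\CZ$ be the induction functor. The endomorphism algebra of
$I(\mathbf1)$ is $\BC J_\bc$, so $I(\mathbf1)=\bigoplus_\chi E_\chi\otimes\rho_\chi$,
where $E_\chi$ affords $\chi$ and the $\rho_\chi$ are distinct simple objects
with twist $1$ \cite{Os2}. We call them \emph{principal}, and write $\chi$ for
$\rho_\chi$ in indices. We have
$$
\Theta_m(x)=\Hom_\CZ(I(\mathbf1),I(x^{\odot m}))
=\bigoplus_\chi E_\chi\otimes\Hom_\CC(\rho_\chi,x^{\odot m}),
$$
and $\rot$ is the generalised rotation of Ng and Schauenburg. Their formula
\cite[\S5]{NS} for its trace, and its analogue for $m=0$, give
\begin{align}
\tr(\rot\circ\,t\mid\Theta_m(x))&=\sum_\chi\chi(t)\sum_\rho
 \bS_{\chi\rho}\,\th_\rho^m\,[\rho:x]\qquad(t\in J_\bc),\label{ns}\\
[\rho:x]&=\sum_\chi\bS_{\rho\chi}\,\chi([x]).\label{ind}
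\end{align}
Both sides are additive in $x$ and vanish on the simple objects outside the
$\CC_\iota$, so only the case of a fusion category is needed. By \eqref{ind},
the entries $\bS_{\rho\chi}$ are real.

\begin{definition}
The set $\Uch(W)$ of unipotent characters is the disjoint union, over the cells
$\bc$, of the sets of simple objects of $\CZ(\CC_\bc)$. The Frobenius eigenvalue
of $\rho$ is $\th_\rho$. For $\rho\in\CZ(\CC_\bc)$ and $b\in\CH$ we put
$$
\Deg\rho=\sum_{\chi\in\CF_\bc}\bS_{\rho\chi}\Feg_\chi(q),\qquad
\langle\rho,b\rangle=\sum_{\chi\in\CF_\bc}\bS_{\rho\chi}\,\chi(b).
$$
\end{definition}

\section{A Lefschetz formula}

For $X\in\CS$, the pivotal structure gives a rotation $\rot$ of
$\Hom^\bullet(R,X^m)$. Put $\nu_m(X)=\sum_k\tr(\rot\mid\Hom^k(R,X^m))\,v^k$.

\begin{theorem}\label{lef}
For all $X\in\CS$ and $m\ge1$,
$$
\nu_m(X)=\frac1P\sum_{\rho\in\Uch(W)}\th_\rho^m\,
\langle\rho,[X]\rangle(v^m)\,\Deg\rho .
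$$
Moreover $\langle\rho,b\rangle\in\BZ[v^{\pm1}]$ for all $b\in\CH$.
\end{theorem}

We build a module over $\BC[\e]$ which sees the cell categories at $\e=0$ and
the space $\Hom^\bullet(R,X^m)$ at $\e=1$. Fix $X$ and $m$, and put $b=[X]$.

\subsection{The deformation}
Let $\CA$ be one of $\CS$, $\CS_i$, $\CS_\bc$. Let $\CN(\CA)$ be the graded
$\BC[\e]$-module generated by the tensors $f_1\otimes\dots\otimes f_m$, where
$f_j\in\Hom^\bullet_\CA(B_{y_{j-1}},XB_{y_j})$ and indices are read modulo $m$.
The relations are
\begin{equation}\label{rel}
\cdots f_j\otimes(f_{j+1}\circ g)\cdots
=\e^k\,\cdots(Xg\circ f_j)\otimes f_{j+1}\cdots
\end{equation}
for $g$ a morphism of degree $k$ between indecomposable objects. The cyclic
permutation $\rot$ acts on $\CN(\CA)$.

\begin{lemma}\label{flat}
The localisation of $\CN(\CA)$ at $\e=0$ is free, and its fibre is
$\bigoplus_{y_1,\dots,y_m}\bigotimes_jV(y_{j-1},XB_{y_j})$.
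\end{lemma}

\begin{proof}
Let $A=\bigoplus\Hom^\bullet(B_y,B_{y'})=A_0\oplus A_+$. The $A$-bimodule
$M=\bigoplus\Hom^\bullet(B_y,XB_{y'})$ is projective for the action by
precomposition. Twist the other action by $g\mapsto\e^{\deg g}g$. Then
$\CN(\CA)$ is $H_0$ of the cyclic tensor product of $m$ copies of $M$, with a
normalised bar complex inserted at each junction. In each internal degree this
is a finite complex of free $\BC[\e]$-modules of finite rank.

At $\e=0$ the twisted action of $A_+$ is zero. The complex then becomes a sum of
tensor products of complexes computing $\mathrm{Tor}^A(M,A_0)$. So its homology
is the stated space, placed in degree $0$. The lemma follows.
\end{proof}

In particular $\CN(\CS)$ has generic rank
\begin{equation}\label{rank}
n=\tr(b^m\mid\CH)|_{v=1}=|W|\,\tau(b^m)|_{v=1}.
\end{equation}

Once $\e$ is inverted, we may allow arbitrary objects at the junctions and
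arbitrary homogeneous $g$ in \eqref{rel}, without changing the module. For
$Z\in\CS$ put
$$
L_Z(f_1\otimes\dots\otimes f_m)=f_1Z\otimes\dots\otimes f_mZ .
$$
This operator commutes with $\rot$, and is additive and multiplicative in $Z$.
To compute it, decompose each $B_{y_j}Z$ into summands $v^{k_j}B_{u_j}$, with
inclusions $i_j$ of degree $k_j$ and projections $p_j$ of degree $-k_j$. By
\eqref{rel},
\begin{equation}\label{loop}
L_Z(f_1\otimes\dots\otimes f_m)
=\sum\e^{-k_1-\dots-k_m}\bigotimes_j(Xp_j\circ f_jZ\circ i_{j-1}).
\end{equation}
So $\CH$ acts on the right, through $v\mapsto\e^{-m}$.

\subsection{The fibre at $\e=0$}
Fix a cell $\bc$. For $Y\in\CC$ put
$\bar X(Y)=\bigoplus_{u\in\bc}V(u,XY)\otimes B_u$, a graded object of $\CC$.

\begin{lemma}\label{module}
The functor $\bar X$ is a functor of right $\CC$-modules. Hence
$\bar X=x\odot-$ for a graded object $x=\bigoplus v^kx_k$ of $\CC$, and
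$\langle\rho,b\rangle=\sum_k[\rho:x_k]\,v^k$.
\end{lemma}

\begin{proof}
Let $Y,Y',Z\in\CC$ and $f:Y'\to XY$. Choose a section $i$, of degree $a$, of
$\pi:Y'Z\to Y'\odot Z$, and put
$$
f\odot Z=X\pi\circ fZ\circ i\ :\ Y'\odot Z\longrightarrow X(Y\odot Z).
$$
Modulo radical morphisms this does not depend on $i$, because two sections
differ by a radical morphism. It also depends only on the class of $f$. Indeed,
if $g$ has positive degree, then $gZ\circ i$ has degree greater than $a$, so is
radical. We obtain a natural map $\bar X(Y)\odot Z\to\bar X(Y\odot Z)$.

Both $(f\odot Z)\odot Z'$ and $f\odot(Z\odot Z')$ are obtained from $fZZ'$ by
composing with the universal projection of degree $-2a$ and with one of its
sections. So they agree. For $Z=\mathbf1$, take for $i$ the morphism induced by
$R\to\mathbf1$; then $f\odot\mathbf1=f$. Thus $\bar X$ is a lax module functor,
and such a functor over a rigid category is strong \cite{DSS}.

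It follows that $b$ acts on the cell subquotient of $\CH$ as left multiplication
by $\sum v^k[x_k]$ on $J_\bc$. So $\chi(b)=\sum v^k\chi([x_k])$ for
$\chi\in\CF_\bc$, and \eqref{ind} gives the last assertion.
\end{proof}

\begin{proposition}\label{generic}
The graded trace of $\rot$ on the multiplicity space of $\chi$ in
$\BC(\e)\otimes\CN(\CS)$ is
$\sum_\rho\bS_{\chi\rho}\th_\rho^m\langle\rho,b\rangle(v^m)$, where $\rho$ runs
over the simple objects attached to the cell of $\chi$.
\end{proposition}

\begin{proof}
A cycle $(y_j)$ which contributes in Lemma~\ref{flat} lies in a single cell.
Lifting bases, we see that over $\BC(\e)$ the $\CN(\CS_i)$ form a filtration of
$\CN(\CS)$ with quotients $\CN(\CS_\bc)$. It is stable under $\rot$ and $\CH$.

The fibre of $\CN(\CS_\bc)$ at $0$ is $\Theta_m(x)$, by Lemma~\ref{module}. Let
$z\in\bc$ and $Z=B_z$. In \eqref{loop} all $k_j$ are at most $a$. So
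$\e^{ma}L_Z$ is regular at $0$, where it sends $\bigotimes f_j$ to
$\bigotimes(f_j\odot Z)$. In other words, $v^{-a}b_z$ reduces to $t_z$.

In particular $\sum b_\iota$ acts invertibly on $\BC(\e)\otimes\CN(\CS_\bc)$,
while the earlier cells act by zero. So all constituents lie in $\CF_\bc$. Now
take the trace of $v^{-a}b_z$ on an eigenspace of $\rot$ in a fixed degree, and
let $\e$ tend to $0$. This shows that $\chi$ has the same multiplicity there as
in the corresponding part of $\Theta_m(x)$.

Finally, only the tensors whose $m$ factors have equal degrees contribute to the
trace of $\rot$. Apply \eqref{ns} to each $x_k$.
\end{proof}

\subsection{The fibre at $\e=1$}
Put $\bH(X)=\bigoplus_Y\Hom^\bullet(Y,XY)/(f\circ g-Xg\circ f)$. Composition of
the $f_j$ identifies the fibre of $\CN(\CS)$ at $\e=1$ with $\bH(X^m)$. The ring
$R$ acts on $\bH(X)$ by right multiplication, and $W$ acts with $s=1-L_{B_s}$.
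The right partial trace over $Y$ defines an $R^W$-linear map
$\cl:\bH(X)\to\Hom^\bullet(R,X)$.

\begin{lemma}\label{one}
The action of $W$ on $\bH(X)$ is semilinear over $R$. The $R$-module $\bH(X)$ is
free of rank $|W|\,\tau(b)|_{v=1}$, and $\cl$ induces an isomorphism
$\bH(X)^W\to\Hom^\bullet(R,X)$.
\end{lemma}

\begin{proof}
We use two relations from \cite{EW2}. First, left multiplication by $p\in R$ on
$B_s$ is right multiplication by $s(p)$, plus the composite $B_s\to R\to B_s$
with $\partial_sp$ inserted. The composite $R\to B_s\to R$ is the root
$\alpha_s$. So
$$
L_{B_s}(fp)=L_{B_s}(f)\,s(p)+f\,(p-s(p)),
$$
which is semilinearity. Secondly, an empty circle of colour $s$ is zero. So
$\cl\circ L_{B_s}=0$, and $\cl$ is $W$-invariant. It is surjective, as one sees
by taking $Y=R$.

Put $n=|W|\,\tau(b)|_{v=1}$, the rank of $\Hom^\bullet(R,X)$ over $R^W$. By
Galois descent, the rank of $\bH(X)$ over $R$ is the rank of $\bH(X)^W$ over
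$R^W$, which is at least $n$. It is therefore enough to show that $\bH(X)$ is
generated by $n$ elements. Since the statement passes to direct summands, we may
assume that $X=B_{s_1}\cdots B_{s_l}$.

Let $R_w$ be the standard bimodule, and put $\Delta_w=\Hom^\bullet(R_w,-)$ and
$\Delta'_w=\Hom^\bullet(-,R_w)$. The following holds by \cite[\S\S5--6]{So}, or
by the double leaves theorem \cite{EW2}; we ignore shifts.
\begin{itemize}
\item The functors $\Delta_w$ and $\Delta'_w$ on $\CS$ are generated by one
element at $B_w$, and vanish on $B_y$ unless $y\ge w$.
\item $\Hom^\bullet(Y,Y')$ has a functorial filtration with quotients
$\Delta_w(Y')\otimes_R\Delta'_w(Y)$.
\item $\Delta_w(B_s-)$ is an extension of $\Delta_w$ and $\Delta_{sw}$.
\end{itemize}
So the bifunctor $\Hom^\bullet(Y,XY')$ is filtered by bifunctors
$\Delta_u(Y')\otimes_R\Delta'_w(Y)$. The number of these with given $(u,w)$ is
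the coefficient of $w$ in $(1+s_1)\cdots(1+s_l)u$. By the first point, the coend
of such a bifunctor is zero if $u\ne w$, and is a cyclic $R$-module if $u=w$.
There are $n$ terms with $u=w$, and coends are right exact.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lef}]
Localise $\CN(\CS)$ at $\e=1$, and let $\bar\CN$ be its quotient by torsion. It
is free of rank $n$, by \eqref{rank}. Right multiplication by a homogeneous
$p\in R_+$ commutes with all morphisms. Moving $p$ once around a tensor shows
that a tensor containing $p$ is killed by $1-\e^{m\deg p}$. So the fibre of
$\bar\CN$ is a quotient of $\bH(X^m)/\bH(X^m)R_+$. By Lemma~\ref{one} the two
spaces have the same dimension, hence are equal.

Proposition~\ref{generic} therefore gives the graded character of
$W\times\langle\rot\rangle$ on this quotient. By Lemma~\ref{one} again,
$\bH(X^m)$ is the tensor product of $R$ with this quotient, and its invariants
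are $\Hom^\bullet(R,X^m)$. The map $\cl$ closes the junction objects into a ring
with $m$ legs, so it intertwines the two rotations. Hence
$$
\nu_m(X)=\sum_\chi\frac{\Feg_\chi}P\sum_\rho\bS_{\chi\rho}\th_\rho^m
\langle\rho,b\rangle(v^m),
$$
which is the formula. Integrality was shown in Lemma~\ref{module}.
\end{proof}

\section{Principal series, $\z$-series, Ennola transform}

\subsection{The principal series}

\begin{corollary}\label{princ}
We have $\Deg\rho_\chi=D_\chi$. The categories $\CC_\iota$ are pseudo-unitary.
\end{corollary}

\begin{proof}
For $m=1$, Theorem~\ref{lef} says that
$D_\chi=\sum_{\chi'}(\bS\bT\bS)_{\chi\chi'}\Feg_{\chi'}$. Apply \eqref{sts},
remembering that principal objects have twist $1$.

By \eqref{ind} and Schur orthogonality, $\rho$ has Perron--Frobenius dimension
$f_\spe\bS_{\rho,\spe}$. The lowest term of $D_\spe$ gives
$\bS_{\spe,\spe}=1/f_\spe$, so $\rho_\spe$ is invertible. Therefore
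$|\bS_{\spe,\spe}|=1/\dim\CC_\iota$. Thus $\dim\CC_\iota=f_\spe$, which is the
Perron--Frobenius dimension of $\CC_\iota$.
\end{proof}

The object underlying $\rho_\spe$ is $\mathbf1$, so its half-braiding is a
monoidal automorphism of the identity functor. We use it to modify the pivotal
structure, so that all dimensions become positive. Everything above remains
valid, and $\rho_\spe$ is now the unit of $\CZ$. We put
$f_\rho=1/\bS_{\rho,\spe}>0$. The lowest term of $\Deg\rho$ is $q^a/f_\rho$.

Note also that $(\Deg\rho)(1)=[\rho:\mathbf1]$ is nonzero exactly when $\rho$ is
principal.

\subsection{The cyclic series}\label{cyc}
Let $w$ be a $\z$-regular element, where $\z=\z_d$ and $d$ is even. Assume that
$w$ generates its centraliser, that $w^{d/2}=w_0$, and that $w$ has length
$2N/d$. Put $n_\rho=\sum_\chi\bS_{\rho\chi}\chi(w)\in\BZ$. By \cite{Sp},
$\Feg_\chi(\z)=\chi(w)$, so $n_\rho=(\Deg\rho)(\z)$. The \emph{$\z$-series} is
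the set of $\rho$ with $n_\rho\ne0$. For such $\rho$ put
$\lambda_\rho=\th_\rho\,q^{-\delta/d}$, where $\delta$ belongs to the cell of
$\rho$.

\begin{proposition}\label{series}
The $\z$-series has $d$ members, of which $\sum_{\chi\in\CF_\bc}\chi(w)^2$
belong to $\bc$, and all $n_\rho$ are $\pm1$. At $v=e^{\pi i/d}$ the
$\lambda_\rho$ take all values in $\mu_d$. Finally
\begin{equation}\label{lagr}
n_\rho\Deg\rho=\frac P{\det(1-qw)}\prod_{\rho'\ne\rho}
\frac1{1-\lambda_\rho/\lambda_{\rho'}} .
\end{equation}
\end{proposition}

\begin{proof}
Let $F_s=[vR\to B_s]$, with $vR$ in degree $0$, and let $F_x$ be the
corresponding Rouquier complex, of class $T_x$. By \cite{LW},
$\Hom^\bullet(R,F_xF_y)$ is acyclic if $xy\ne1$. For $0<m<d$, the complex
$F_w^m$ is homotopic to $F_{w^j}F_{w^{m-j}}$ with $j,m-j\le d/2$. So
$\Hom^\bullet(R,F_w^m)$ is acyclic.

The rotation, with Koszul signs, is an automorphism of this complex. Only the
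terms $(F_w^{(i)})^m$, where $F_w^{(i)}$ is the term of degree $i$, contribute
to its Lefschetz number. Hence $\sum_i(-1)^i\nu_m(F_w^{(i)})=0$. Since
$T_w^d=T_{w_0}^2$, we have $\langle\rho,T_w\rangle=n_\rho q^{(N-\delta)/d}$.
Theorem~\ref{lef} now gives
$$
\sum_\rho n_\rho\lambda_\rho^m\Deg\rho=0\qquad(0<m<d).
$$
For $m=0$ the sum is $\sum_\chi\chi(w)\Feg_\chi=P/\det(1-qw)$.

Specialise $v$ to $e^{\pi i/d}$, and count each $\lambda_\rho$ with multiplicity
$n_\rho^2$. We obtain $\sum_\chi\chi(w)^2=d$ nonzero numbers whose first $d-1$
power sums vanish. The trivial character contributes the number $1$. So these
numbers are the $d$-th roots of unity, and $n_\rho=\pm1$. Solving the Vandermonde
system gives \eqref{lagr}.
\end{proof}

\subsection{The Ennola transform}

\begin{proposition}\label{ennola}
Assume that $w_0=-1$. For each cell there is an invertible object $E\in\CZ$
whose class acts on $\chi$ by the sign $\chi(w_0)/\chi(1)$, multiplied by
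$(-1)^a$. We have $\Deg(E\odot\rho)(q)=(-1)^a(\Deg\rho)(-q)$.
\end{proposition}

\begin{proof}
Put $F=F_{w_0}$. Conjugation by $F$ fixes $F_s$. So it fixes $B_s$, which up to
shift is the cone of the nonzero morphism $F_s\to vR$, unique up to a scalar.
Hence it preserves $\CS$. In the derived category of bimodules $F$ is a shift of
$R_{w_0}$, and multiplication by $i^k$ in degree $k$ identifies
$R_{w_0}YR_{w_0}^{-1}$ with $Y$. We obtain isomorphisms $FY\simeq YF$, natural
and multiplicative in $Y\in\CS$.

Let $C$ be a minimal bounded complex over $\CS_\bc$. Let $k(C)$ be the largest
$k$ such that some $v^kB_u$ occurs in $C$, and let $\Top C$ be the corresponding
homologically graded object of $\CC$. The differential strictly lowers $k$. So
the projection $C\to\Top C$ is a morphism of complexes, universal among
morphisms of degree $-k(C)$ to homological shifts of objects of $\CC$. For the
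same reason, the minimal complex of $CC'$ has nothing above $k(C)+k(C')+a$, and
its part in that degree is $\Top C\odot\Top C'$.

Let $\kappa$ be the maximum of $k(FY)$ for $Y\in\CC$, and let $G(Y)$ be the part
of $FY$ in degree $\kappa$. Both $G(Y\odot Z)$ and $G(Y)\odot Z$ are the part of
$FYZ$ in degree $\kappa+a$. So is $Y\odot G(Z)$, by means of $FY\simeq YF$. These
identifications come from universal properties, so they are compatible with
triple products. (One rescales $FY\simeq YF$ by $i^{\pm a}$, because $\pi$ has
degree $-a$.) Thus $G$ is an endofunctor of the bimodule category $\CC$. That
is, $G=E\odot-$ for a nonzero homologically graded object $E$ of $\CZ$.

In the same way $F^{-1}$ gives $\kappa'$ and $E'$. Comparing the top parts in
$(FY)(F^{-1}Z)\simeq YZ$, we get $\kappa+\kappa'=0$ and $E\odot E'=\mathbf1$. So
$E$ is invertible and lies in one homological degree.

Now $T_{w_0}$ acts on $\chi$ by $v^{N-\delta}\chi(w_0)/\chi(1)$, with an exponent
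independent of $\chi$. Its image in $J_\bc[v^{\pm1}]$ is therefore homogeneous,
and equal to $\pm v^\kappa[E]$. The sign is fixed by $\spe([E])>0$. By
\eqref{ind}, passing from $\rho$ to $E\odot\rho$ multiplies $\bS_{\rho\chi}$ by
the stated sign. Finally $\Feg_\chi(-q)=\Feg_\chi(q)\,\chi(w_0)/\chi(1)$.
\end{proof}

\subsection{Galois conjugation}
Each $\sigma\in\mathrm{Gal}(\bar\BQ/\BQ)$ induces a permutation
$\rho\mapsto\hat\sigma\rho$ of the simple objects of $\CZ$. The row of $\bS$ at
$\hat\sigma\rho$ is, up to sign, the image under $\sigma$ of the row at $\rho$,
and $\th_{\hat\sigma\rho}=\sigma^2(\th_\rho)$ \cite{DLN}. Hence
$\Deg\hat\sigma\rho=\pm\sigma(\Deg\rho)$.

\section{Determination of $\Uch(W)$ in types $H_3$ and $H_4$}\label{h4}

We use the character tables and the generic degrees \cite{AL,GP}. We put
$\ga=(1+\sqrt5)/2$, and fix $\sigma$ with $\sigma(\z_{60})=\z_{60}^7$.

\subsection{The small families}
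Apart from one family of $H_4$, each family has one or two characters. In the
first case $\CZ$ is trivial. In the second case $\CC_\iota$ has two simple
objects, and \cite{Os1} leaves two possibilities.

If the $f_\chi$ are $(5\pm\sqrt5)/2$, then $\CC_\iota$ is the pseudo-unitary
Fibonacci category. Its centre has twists $1,1,\z_5^2,\z_5^3$, and gives the
data of the large family of $I_2(5)$.

If the $f_\chi$ are $2$, then $\CC_\iota$ is pointed, and the twists are either
$1,1,1,-1$ or $1,1,i,-i$. Here $\delta=15$ in $H_3$, and $\delta=45$ or $75$ in
$H_4$. For a Coxeter element, of order $d=10$ or $30$,
Proposition~\ref{series} gives two objects with $\th^d=\z^\delta=-1$. So the
second alternative holds. These are the data of \cite{Lu2,Lu3}.

\subsection{Seventy-two objects}
From now on $W$ has type $H_4$ and $\bc$ is the large cell. It has $16$
characters, with $a=6$ and $\delta=60$. We write
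$$
\Deg\rho=\frac{q^6P}{f_\rho Q_\rho},\qquad Q_\rho(0)=1 .
$$

Proposition~\ref{series} applies with $d=12,20,30$. In one series and one family
the twists are distinct. So the character table shows that the members outside
$\bc$ are as follows.
$$
\begin{array}{c|l}
d&\text{values of }\delta\text{, with the twists}\\\hline
12&0,48,72,120:\ 1\\
20&0,120:\ 1\qquad 40,80:\ 1,\z_5^2,\z_5^3\\
30&0,120:\ 1\qquad 30,90:\ 1,\z_5^2,\z_5^3\qquad 45,75:\ i,-i
\end{array}
$$
For these members, the numbers $\th\,\z^{(60-\delta)/d}$ are the roots of
$m_{12}=\P_{12}$, $m_{20}=\P_{20}$ and $m_{30}=\P_{30}\P'_{15}$. (The notation
is explained in the appendix.) Hence the series contains one object of $\CZ$
with twist $\th$, for each $\th\in\mu_d$ with $m_d(\th)\ne0$.

Put $\psi_\th(x)=(1-\th x)(1-\th^{-1}x)$ and
$\Psi_\th=\psi_\th\,\psi_{\th\z_5^2}\,\psi_{\th\z_5^3}$. By \eqref{lagr}, this
object has $f=d/|m_d(\th)|$ and
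$$
Q=\begin{cases}
\P_{12}\,\psi_\th(q)\,\psi_\th(q^5)&(d=12),\\
\P'_{20}\,\Psi_\th(q)\,\psi_\th(q^3)&(d=20),\\
\P'_{30}\,\Psi_\th(q)\,\psi_\th(q^2)\,\psi_{-\th^2}(q)&(d=30).
\end{cases}
$$
Take these objects and the principal ones, and apply $E$ and $\hat\sigma$. We
obtain rows 1--17 of the table in the appendix. They contain $72$ objects,
distinguished by their degrees and twists. The twists of the images under $E$
are determined in the next subsection.

\subsection{Parity}
The square of $E$ has underlying object $\mathbf1$. So it is principal with
$f=120\ga^6$, and is the unit. Put $\eta(\rho)=\bS_{E,\rho}/\bS_{\spe,\rho}=\pm1$,
and call $\rho$ even or odd accordingly. Writing $E\rho$ for $E\odot\rho$, we
have, as in any modular category,
\begin{equation}\label{current}
\bS_{E\rho,\rho'}=\eta(\rho')\bS_{\rho\rho'},\qquad
\th_{E\rho}=\th_E\,\eta(\rho)\,\th_\rho .
\end{equation}
The function $\eta$ is Galois invariant, and
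$\eta(\rho_\chi)=\chi(w_0)/\chi(1)$.

For $d=12,20$, the element $-w$ is conjugate to $w$, so $E$ preserves the
series. The formulae for $Q$ show that it changes $\th$ into $-\th^{\pm1}$. The
object with $d=12$ and $\th=1$ is $\phi_{48,9}$, which is odd. Hence $\th_E=1$,
and the members of these two series with $\th\ne\pm i$ are odd. Together with
the parity of the principal objects, this shows that rows 11--17 are odd and
rows 1--5 are even.

Call $14400/f_\rho^2$ the \emph{weight} of $\rho$. The rows of $\bS$ at the unit
and at $E$ are orthonormal. So the even objects have total weight $7200$, and so
have the odd objects. Rows 11--17 have weight $7192$. Every Galois orbit in rows
6--10 has weight greater than $8$, so these rows are even. Now rows 1--10 have
weight $7200$. \emph{They therefore contain all the even objects.}

\subsection{The last two objects}
On the space with basis the simple objects, $E$ acts as a permutation and $\eta$
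as a diagonal matrix. These two involutions commute, and by \eqref{current} they
are exchanged by $\bS$. So $\bS$ maps the subspace where $(\eta,E)=(1,-1)$ onto
the subspace where $(\eta,E)=(-1,1)$. In other words, the number of free
$E$-orbits of even objects is the number of $E$-orbits of odd objects.

Of the $40$ even objects, those fixed by $E$ are the six in rows 6 and 7. So
there are $17$ orbits of odd objects. They are free, since $E$ changes the sign
of their twists. Rows 11--17 contain $16$ of them. Hence exactly two objects
remain. They are exchanged by $E$ and have total weight $8$, so they have
$f=60$.

Let $h_\rho=-Q_\rho'(0)$. The only fake degree of the family with a term in
$q^7$ is that of $\chi=\phi_{24,7}$, for which $f_\chi=30\ga^4$. So
$\bS_{\rho\chi}=h_\rho/f_\rho$, and the entry of \eqref{sts} at $(\spe,\chi)$
gives
\begin{equation}\label{last}
\sum_\rho\frac{14400}{f_\rho^2}\,\th_\rho h_\rho=480\ga^{-4}=2400-1440\ga .
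\end{equation}
Since $h_{E\rho}=-h_\rho$, the even objects contribute $0$. Rows 11--17
contribute, in this order,
$$
400,\quad144,\quad224,\quad288,\quad800,\quad-576(\ga-1),\quad-864\ga ,
$$
with sum $2432-1440\ga$. So the last two objects have $\th h=-4$. As $h$ is
real, one has $(\th,h)=(1,-4)$ and the other has $(\th,h)=(-1,4)$.

\subsection{Comparison with the spets}\label{compare}
Let $\mathcal U$ be the large family of the spets of $H_4$, with signs chosen so
that the lowest coefficients of the degrees are positive. It has $74$ members
\cite{Lu2} and satisfies the axioms of \cite[\S5]{BMM}. Let $\bS'$ be Malle's
Fourier matrix, normalised so that the modular relation takes the form below. In
Lusztig's convention this means multiplying by the permutation matrix of complex
conjugation. By \cite{Ma,GM}:
\begin{itemize}
\item[(M)] $\bS'$ is real and symmetric, $\bS'^2=(\bS'\bT)^3=1$ for the diagonal
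matrix $\bT$ of Frobenius eigenvalues, $\bS'$ carries fake degrees to degrees,
and its Verlinde coefficients are nonnegative integers.
\end{itemize}

For $w$ as above, the axioms describe the $\z$-series by a Hecke algebra of the
cyclic group $\langle w\rangle$. Up to a common factor its parameters are the
$\lambda_\rho$. They specialise to the $d$-th roots of unity, and
$\sum\chi(w)^2$ of them belong to each family. The formula for the Schur
elements turns the degrees into \eqref{lagr}. So these series of $\mathcal U$
are the same as ours. The other primitive roots of unity give the conjugate
series, and the Ennola axiom gives the images under $E$. Hence $\mathcal U$
contains rows 1--17.

Both $\mathcal U$ and our set satisfy
\begin{equation}\label{gram}
\sum_\rho(\Deg\rho)(x)\,(\Deg\rho)(y)=\sum_\chi\Feg_\chi(x)\Feg_\chi(y).
\end{equation}
Let $D(q)$ and $D(-q)$ be our last two degrees, and $D_1,D_2$ those of
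$\mathcal U$. By \eqref{gram}, the two pairs differ by an orthogonal
transformation. The polynomial $D$ is not even, since $h\ne0$. So the Ennola
transform must exchange $D_1$ and $D_2$, and they have equal lowest
coefficients. This forces $\{D_1,D_2\}=\{D(q),D(-q)\}$. By (M), equation
\eqref{last} also holds for $\mathcal U$, so the two eigenvalues agree as well.

\section{The Fourier matrix}

We now identify $\mathcal U$ with the set of simple objects of $\CZ$. An object
is determined by its degree and twist, so it is self-dual and $\bS$ is real.

\begin{proposition}\label{unique}
We have $\bS'=\bS$.
\end{proposition}

\begin{proof}
The $16$ fake degrees are linearly independent, so $\bS$ and $\bS'$ have the
same principal columns. We use two standard consequences of (M) \cite{Ga}: an
index of dimension $1$ defines a permutation satisfying \eqref{current}, and
$\sigma(\bS')=G'\bS'=\bS'G'^{-1}$ for a signed permutation matrix $G'$.

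\smallskip\noindent\textsl{First step: $26$ columns.}
The permutation defined by $E$ for $\bS'$ changes $q$ into $-q$ in the degrees,
because its signs $\eta'$ are known on principal objects. The second equation of
\eqref{current} then gives $\eta'=\eta$ outside row 6. On row 6 the equality
follows from $\sum\eta'(\rho)/f_\rho^2=0$.

So $\bS'=\bS$ on the span $V_1$ of the principal objects and their images under
$E$, that is, of rows 1--5 and 11--14. Put $V_2=\bS V_1$. It is spanned by the
principal columns and their products with $\eta$. The two matrices also agree on
$V_2$ and, by \eqref{sts}, on $\bT^{\pm1}V_2$.

\smallskip\noindent\textsl{Second step: Galois symmetry.}
Put $\bT'=G'^{-1}\bT^{-7}G'$. Applying $\sigma$ to \eqref{sts} gives
\begin{equation}\label{gal}
\bS'\bT^7\sigma(u)=\th\,\bT'u,
\end{equation}
where $u$ is the column at an object of $V_1$ with twist $\th=\pm1$. For $\bS$
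the same holds with $\bT^{17}$ in place of $\bT'$. The diagonal matrices $\bT'$
and $\bT^{17}$ differ by a permutation of objects with equal degrees. Pair
\eqref{gal} with the vectors $\bS'\bT^{-1}u_1=\bT u_1$, for principal columns
$u_1$, and subtract the same equation for $\bS$. We get
$$
\sum_\rho(\bT'_\rho-\th_\rho^{17})\,\th_\rho\,
\frac1{f_\rho^2Q_\rho(x)Q_\rho(y)}=0 .
$$
Only rows 6--10 and 15--17 can contribute. Take these rows in the order
$6,15,16,17,7,8,10,9$. Each $Q$ is then singled out from the remaining ones by
two of its roots. So the functions $1/Q(x)Q(y)$ are linearly independent, and
$\sum\bT'_\rho\th_\rho=\sum\th_\rho^{18}$ on each set of objects of equal degree.

For a pair with twists $\th^{\pm1}$, an exchange would replace
$\th^{18}+\th^{-18}$ by the different number $\th^{16}+\th^{-16}$. In row 7,
only the trivial rearrangement gives the required value $2(\z_5^2+\z_5^3)$. So
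$\bT'=\bT^{17}$, and $G'$ induces the same permutation as $\hat\sigma$.

Using the powers of $\sigma$ and complex conjugation, we conclude that
$\bS'=\bS$ on $\bT^kV_2$ for $k=0$ and $k=\pm7^j$. These nonzero exponents are
odd and cover all units modulo $15$.

\smallskip\noindent\textsl{Third step: what is left.}
Let $(x_\rho)$ be orthogonal to $V_1$ and to these spaces. It is supported on
rows 6--10 and 15--18. For each of our exponents $k$, and for each parity
separately,
\begin{equation}\label{left}
\sum x_\rho\,\th_\rho^k\Deg\rho=0 .
\end{equation}
Evaluating the even sum at $\z_{12}$ shows that $x$ vanishes on row 6.

Let $\xi$ be a primitive root of unity of order $15$ or $30$, and fix a parity.
The remaining objects of that parity with $(\Deg\rho)(\xi)\ne0$ have distinct
twists, which lie all in $\mu_{15}$ or all in $-\mu_{15}$. We regard
$x_\rho(\Deg\rho)(\xi)$ as a function $y$ on $\mu_{15}=\mu_3\times\mu_5$,
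extended by zero. By \eqref{left} we have $y(\alpha\beta)=A(\alpha)+B(\beta)$
for some functions $A$ and $B$, and $\sum y=0$. By the table, $y$ vanishes at
$1$ and at $\z_3^{\pm1}\z_5^{\pm2}$. So we may take
$$
A(\z_3^{\pm1})=B(\z_5^{\pm2})=0,\qquad B(1)=-A(1),\qquad
2A(1)+3B(\z_5)+3B(\z_5^{-1})=0 .
$$
Thus $y$ is determined by its values $B(\z_5^{\pm1})$ at the twists of row 7.

For odd objects these values are zero. So $x$ vanishes on rows 15--17, and then
on row 18 by \eqref{left} for $k=0,1$. For even objects, $x$ is determined by
the two numbers $B(\z_5^{\pm1})$ for $\xi=\z_{30}$.

There is one more relation. Let $\rho_1,\rho_2$ be the two objects of row 10
with twist $\z_5^2$ and with $\P_1^2$ dividing $Q$. Then
$\Deg\rho_2=-\sigma(\Deg\rho_1)$, and $\sigma$ also changes the sign of the
degree in row 7. Comparing $\xi=\z_{30}$ with $\xi=\z_{30}^7$ gives
$x_{\rho_1}=x_{\rho_2}$. On the other hand, the term of lowest order at $q=1$
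in \eqref{left}, for $k=\pm1$, shows that a positive combination of $x_{\rho_1}$
and $x_{\rho_2}$ is zero. So $A(1)=0$, and the possible $x$ form a space of
dimension at most $1$.

Hence $\bS^{-1}\bS'$ is the identity or a reflection. But
$(\bS\bT)^3=(\bS'\bT)^3=1$ gives $\det\bS=\det\bS'$.
\end{proof}

\subsection{The main theorem}
We collect what has been proved.

\begin{theorem}
Let $W$ be a finite Coxeter group.
\begin{enumerate}
\item The centres $\CZ(\CC_\bc)$ are pseudo-unitary modular categories. Their
simple objects satisfy the Lefschetz formula~\ref{lef}, and the principal ones
have the generic degrees as degrees. The cyclic $\z$-series are given by
Proposition~\ref{series}, and the Ennola transform by
Proposition~\ref{ennola}.
\item Let $W$ be of type $H_3$ or $H_4$. Then $\Uch(W)$ is in bijection with the
set of unipotent characters of the split spets of $W$. The bijection preserves
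families and, up to sign, degrees. It takes twists to the roots of unity in the
Frobenius eigenvalues, and $S$-matrices to Fourier matrices, normalised as in
\S\ref{compare}.
\end{enumerate}
In particular, Malle's exotic Fourier transform is the $S$-matrix of a modular
category of rank $74$ and dimension $(120\ga^6)^2$.
\end{theorem}

The dihedral groups are treated in \cite{RT} and the Weyl groups in \cite{Lu5}.
So Lusztig's conjecture holds for all finite Coxeter groups.

\appendix
\section{Table for the large family of $H_4$}

If $5$ divides $n$, we write $\P_n=\P'_n\P''_n$ over $\BQ(\sqrt5)$, with
$\P'_n(\z_n)=0$. The automorphism $\sigma$ exchanges $\P'_n$ and $\P''_n$, and
$\hat\sigma$ replaces $f$ by $|\sigma(f)|$. The transform $E$ preserves $f$, and
exchanges
$$
\P_1\leftrightarrow\P_2,\quad\P_3\leftrightarrow\P_6,\quad
\P'_5\leftrightarrow\P''_{10},\quad\P''_5\leftrightarrow\P'_{10},\quad
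\P'_{15}\leftrightarrow\P''_{30},\quad\P''_{15}\leftrightarrow\P'_{30}.
$$
It preserves the twists in rows 1--10 and changes their sign in rows 11--18.

A row consists of the objects displayed and of their images under $E$ and
$\hat\sigma$. The origin is a principal character or a value of $d$. Row 13 is
the image under $E$ of the object with $d=30$ and $\th=-1$. The last two columns
give the number of objects in the row and their total weight. The polynomial $Q$
in row 18 comes from \eqref{gram}; it is not used in the proofs.

{\small
$$
\begin{array}{r|c|c|l|c|r|r}
&\th&f&Q&\text{origin}&\#&\text{weight}\\\hline
1&1&120\ga^6&\P_1^4{\P'_5}^2\P_6^2{\P'_{10}}^2&\phi_{24,6}&4&644\\
2&1&8&\P_1^4\P_3^2\P_5^2&\phi_{8,12}&2&450\\
3&1&40&\P_1^4\P_3^2\P_{10}^2&\phi_{40,8}&2&18\\
4&1&10&\P_1^4\P_2^4\P_3^2\P_{10}&\phi_{10,12}&2&288\\
5&1&30\ga^2&\P_1^4\P_2^4{\P''_5}^2\P'_{30}&30&4&224\\
6&\pm i&4&\P_4^2\P_{12}\P_{20}&12&2&1800\\
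7&\z_{15}^{\pm2},\z_{15}^{\pm7}&3\sqrt5&\P_{15}\P_{30}&30&4&1280\\
8&\z_3^{\pm1}&6\sqrt5&\P_3^2\P_6^2\P'_{15}\P'_{30}&30&4&320\\
9&\z_5^{\pm1}&30\ga^{-2}&\P_5^2{\P'_{10}}^2\P'_{30}&30&8&448\\
10&\z_5^{\pm2}&10\ga&\P_1^2{\P'_5}^2\P''_5{\P''_{10}}^2\P'_{30}&30&8&1728\\\hline
11&1&12&\P_1^4\P_5^2\P_{12}&12&2&200\\
12&1&20&\P_1^4\P_3^2{\P''_5}^2\P'_{20}&20&4&144\\
13&1&30\ga^{-4}&\P_1^4\P_4^2{\P''_5}^2\P''_{15}&30&4&1504\\
14&1&10&\P_1^4\P_3^2\P_4^2\P_5&\phi_{8,13}&2&288\\
15&\z_3^{\pm1}&6&\P_3^2\P_{12}\P_{15}&12&4&1600\\
16&\z_5^{\pm1}&10\ga^{-1}&\P_5^2\P'_{15}\P'_{20}&20&8&1728\\
17&\z_5^{\pm2}&10\ga&\P_1^2{\P'_5}^2\P''_5\P''_{15}\P'_{20}&20&8&1728\\
18&1&60&\P_3^2\P_4^2\P_5^2&&2&8
\end{array}
$$}

In rows 11--17, the displayed objects have
$h=2,\ 2-2\ga,\ \ga^{-4},\ 1,\ -1,\ \ga-2,\ 1$.

\begin{thebibliography}{BMM}
\bibitem[AL]{AL} D.~Alvis and G.~Lusztig, \emph{The representations and generic
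degrees of the Hecke algebra of type $H_4$}, J. reine angew. Math. 336 (1982).
\bibitem[BPW]{BPW} A.~Beliakova, K.~Putyra and S.~Wehrli, \emph{Quantum link
homology via trace functor I}, Invent. Math. 215 (2019).
\bibitem[BFO]{BFO} R.~Bezrukavnikov, M.~Finkelberg and V.~Ostrik,
\emph{Character $D$-modules via Drinfeld center of Harish-Chandra bimodules},
Invent. Math. 188 (2012).
\bibitem[BMM]{BMM} M.~Brou\'e, G.~Malle and J.~Michel, \emph{Split spetses for
primitive reflection groups}, Ast\'erisque 359 (2014).
\bibitem[DLN]{DLN} C.~Dong, X.~Lin and S.-H.~Ng, \emph{Congruence property in
conformal field theory}, Algebra Number Theory 9 (2015).
\bibitem[DSS]{DSS} C.~Douglas, C.~Schommer-Pries and N.~Snyder, \emph{The
balanced tensor product of module categories}, Kyoto J. Math. 59 (2019).
\bibitem[EH]{EH} B.~Elias and M.~Hogancamp, \emph{Categorical diagonalization of
full twists}, arXiv:1801.00191.
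\bibitem[ERT]{ERT} B.~Elias, L.~Rogel and D.~Tubbenhauer, \emph{Idempotents,
traces, and dimensions in Hecke categories}, preprint.
\bibitem[EW1]{EW1} B.~Elias and G.~Williamson, \emph{The Hodge theory of Soergel
bimodules}, Ann. of Math. 180 (2014).
\bibitem[EW2]{EW2} B.~Elias and G.~Williamson, \emph{Soergel calculus},
Represent. Theory 20 (2016).
\bibitem[EW3]{EW3} B.~Elias and G.~Williamson, \emph{Relative hard Lefschetz for
Soergel bimodules}, J. Eur. Math. Soc. 23 (2021).
\bibitem[Et]{Et} A.~Eteve, \emph{Generic unipotent representations of finite
reductive groups}, arXiv:2611.16014.
\bibitem[Ga]{Ga} T.~Gannon, \emph{Modular data: the algebraic combinatorics of
conformal field theory}, J. Algebraic Combin. 22 (2005).
\bibitem[Ge]{Ge} M.~Geck, \emph{PyCox: computing with (finite) Coxeter groups and
Iwahori--Hecke algebras}, LMS J. Comput. Math. 15 (2012).
\bibitem[GM]{GM} M.~Geck and G.~Malle, \emph{Fourier transforms and Frobenius
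eigenvalues for finite Coxeter groups}, J. Algebra 260 (2003).
\bibitem[GP]{GP} M.~Geck and G.~Pfeiffer, \emph{Characters of finite Coxeter
groups and Iwahori--Hecke algebras}, Oxford University Press, 2000.
\bibitem[LW]{LW} N.~Libedinsky and G.~Williamson, \emph{Standard objects in
2-braid groups}, Proc. London Math. Soc. 109 (2014).
\bibitem[Lu1]{Lu1} G.~Lusztig, \emph{Coxeter orbits and eigenspaces of
Frobenius}, Invent. Math. 38 (1976).
\bibitem[Lu2]{Lu2} G.~Lusztig, \emph{Coxeter groups and unipotent
representations}, Ast\'erisque 212 (1993).
\bibitem[Lu3]{Lu3} G.~Lusztig, \emph{Exotic Fourier transform}, Duke Math. J. 73
(1994).
\bibitem[Lu4]{Lu4} G.~Lusztig, \emph{Hecke algebras with unequal parameters},
arXiv:math/0208154v2.
\bibitem[Lu5]{Lu5} G.~Lusztig, \emph{Unipotent representations as a categorical
centre}, Represent. Theory 19 (2015).
\bibitem[Ma]{Ma} G.~Malle, \emph{Appendix: an exotic Fourier transform for
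$H_4$}, Duke Math. J. 73 (1994).
\bibitem[NS]{NS} S.-H.~Ng and P.~Schauenburg, \emph{Congruence subgroups and
generalized Frobenius--Schur indicators}, Comm. Math. Phys. 300 (2010).
\bibitem[Os1]{Os1} V.~Ostrik, \emph{Fusion categories of rank 2}, Math. Res.
Lett. 10 (2003).
\bibitem[Os2]{Os2} V.~Ostrik, \emph{Pivotal fusion categories of rank 3}, Mosc.
Math. J. 15 (2015).
\bibitem[Re]{Re} W.~Reeves, \emph{Unipotent representations and the categorical
trace of Frobenius}, arXiv:2609.39721.
\bibitem[RT]{RT} L.~Rogel and U.~Thiel, \emph{The center of the asymptotic Hecke
category and unipotent character degrees}, arXiv:2307.07276.
\bibitem[So]{So} W.~Soergel, \emph{Kazhdan-Lusztig-Polynome und unzerlegbare
Bimoduln \"uber Polynomringen}, J. Inst. Math. Jussieu 6 (2007).
\bibitem[Sp]{Sp} T.~A.~Springer, \emph{Regular elements of finite reflection
groups}, Invent. Math. 25 (1974).
\end{thebibliography}
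\end{document}
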